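\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}

\title{Sharp forbidden intersection theorems without primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal exponent in the Frankl--R\"odl theorem for two uniform families, for all values of the parameters. We deduce two exact results for large $n$. First, we find the largest binary codes of length $n$ that avoid one even distance $d\ge n/2$. The case $d=n/2$ proves Frankl's conjecture on the independence number of the orthogonality graph for all large $n$. Second, we solve Erd\H{o}s's problem on the largest family of subsets of $[n]$ with no intersection of size $\ell$, for $\eps n\le \ell\le0.29n$. For $\ell=\lfloor n/4\rfloor$, where Frankl and R\"odl proved the bound $1.99^n$, the answer is $(1.9378\ldots+o(1))^n$.
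\end{abstract}

\section{Introduction}

We identify subsets of $[n]$ with points of $Q_n=\{0,1\}^n$. We write $\bar x$ for the complement of $x$, and $\bar X=\{\bar x:x\in X\}$. The Hamming ball with centre $c$ and radius $s$ is $\cB(c,s)$. Its size is $V_n(s)=\sum_{j\le s}\binom nj$, and it is empty if $s<0$. Let $H(p)=-p\ln p-(1-p)\ln(1-p)$.

\subsection*{Uniform families}

Suppose that no two members of $\cF\subseteq\binom{[n]}k$ meet in exactly $\ell$ points. Frankl and Wilson \cite{FW} proved that $|\cF|\le\binom n{k-\ell-1}$ if $k>2\ell$ and $k-\ell$ is a prime power. Frankl and R\"odl \cite{FR} obtained an exponential saving with no arithmetic assumption, and also for two families, but with a weak exponent. Keevash and Long \cite{KL} gave another proof, and Dodos and Karamanlis \cite{DK} treated sparse parameters. Exact results are known when $\ell$ is small; see for example \cite{EKL}.

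When $k$ and $\ell$ are linear in $n$, the best general bound is due to Kupavskii, Sagdeev and Zakharov \cite{KSZ}. Its saving in the exponent is a third or a quarter of the Frankl--Wilson saving; see \cite{AKKR} for a recent account. For $k=n/2$ and $\ell=n/4$ it gives at best $(1.915+o(1))^n$. Our first result gives the true exponent for two families.

\begin{theorem}\label{thm:cross}
Suppose that the integers
\[
m_{11}=\ell,\qquad m_{10}=k-\ell,\qquad m_{01}=k'-\ell,\qquad m_{00}=n-k-k'+\ell
\]
are nonnegative. If $A\subseteq\binom{[n]}k$ and $B\subseteq\binom{[n]}{k'}$ satisfy $|x\cap y|\ne\ell$ for all $x\in A$, $y\in B$, then
\[
|A||B|\le e^{O(n^{2/3}\ln n)}\max\left\{\binom n{m_{10}}\binom n{m_{01}},\ \binom n{m_{00}}\binom n{m_{11}}\right\},
\]
with an absolute implied constant. If all $m_{ij}$ are positive, some such pair has $|A||B|$ at least $n^{-O(1)}$ times this maximum.
\end{theorem}

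If $k=k'$ and $k-\ell\ge n/4$, the first term is the larger one. In this range the Frankl--Wilson bound therefore holds, up to a factor $e^{o(n)}$, with no arithmetic assumption. For $k=n/2$ and $\ell=n/4$ the correct base is $4/3^{3/4}=1.7547\ldots$.

\subsection*{Codes with a forbidden distance}

Let $\alpha(n,d)$ be the largest size of a subset of $Q_n$ with no two points at distance $d$. For odd $d$ it equals $2^{n-1}$, so let $d$ be even. The number $\alpha(n,n/2)$ is the independence number of the orthogonality graph on $\{\pm1\}^n$. Frankl conjectured (see \cite[p.~275]{FR} and \cite{IT}) that
\[
\alpha(n,n/2)=4V_{n-1}(n/4-1)\qquad\text{whenever }4\mid n.
\]
He proved this when $n/4$ is an odd prime power \cite{Fr86}. Ihringer and Tanaka \cite{IT} proved it when $n$ is a power of two, and they also record the case $n=24$. The spherical analogue, the double cap conjecture, is proved in the recent preprint \cite{cap} using projective deformations.

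At the other end of the range, Jiang and Yang \cite{JY} determined $\alpha(n,d)$ for $n-\sqrt n+2\le d\le n-2$. This was the binary case left open by Keevash, Lifshitz, Long and Minzer \cite{KLLM}. We cover both ends and everything between them.

\begin{theorem}\label{thm:codes}
There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and all even $d$ with $n/2\le d<n$,
\[
\alpha(n,d)=2V_{n-1}(d/2-1)+2V_{n-1}(n-3d/2-1).
\]
A code is extremal if and only if each of its two weight-parity classes becomes, on deleting the last coordinate, a set of the form $\cB(c,d/2-1)\cup\cB(\bar c,n-3d/2-1)$ in $Q_{n-1}$. In particular, Frankl's conjecture holds for all large $n$.
\end{theorem}

\subsection*{Erd\H{o}s's problem}

Let $T(n,\ell)$ be the largest size of a family of subsets of $[n]$ in which no two distinct members meet in exactly $\ell$ points. Frankl and F\"uredi \cite{FF} determined it for fixed $\ell$ and large $n$. Erd\H{o}s offered \$250 for a proof that $T(n,\lfloor n/4\rfloor)<(2-\eps)^n$, and Frankl and R\"odl \cite{FR} proved the bound $1.99^n$. We find the exact value.

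\begin{theorem}\label{thm:erdos}
Let $\eps>0$, $n\ge n_0(\eps)$ and $\eps n\le\ell\le0.29n$. Put $h=(n+\ell)/2$. Up to permuting $[n]$, the unique family attaining $T(n,\ell)$ consists of all sets of size less than $\ell$, all sets of size greater than $h$ and, if $h$ is an integer, all $h$-subsets of $[n-1]$. In particular, $T(n,\lfloor n/4\rfloor)^{1/n}\to e^{H(3/8)}=1.9378\ldots$.
\end{theorem}

We do not compute the constants $n_0$, so Frankl's conjecture remains open in finitely many dimensions. For a single family, we do not claim that Theorem~\ref{thm:cross} is sharp when its second term is the larger one.

\subsection*{Method and tools}

Frankl and R\"odl delete one coordinate at a time, using unions and intersections of sections to widen the forbidden interval. We keep this idea, but let each member of $A$ carry its own forbidden interval. This makes more operations available at once and leads to a sharp inequality for a single step (Lemma~\ref{lem:step}). The exact results also use a new removal lemma with exponentially small error (Lemma~\ref{lem:removal}).

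The pairing of layers in Section~\ref{sec:erdos} goes back to \cite{Ka,FF}. The parity reduction and the use of components with disjoint neighbourhoods in Section~\ref{sec:codes} follow \cite{JY}.

Besides the Erd\H{o}s--Ko--Rado theorem, we use the following known results. The $g$-shadow of a family consists of all $g$-subsets of its members.
\begin{itemize}
\item \emph{Bollob\'as} \cite{Bo}. If $|x_i|=a$, $|y_i|=b$, and $x_i\cap y_j=\varnothing$ exactly when $i=j$, then there are at most $\binom{a+b}a$ indices $i$.
\item \emph{Kruskal--Katona}, in the form of \cite{BT}. If a family of $k$-sets has density $\mu$ in its layer and $1\le g\le k$, then its $g$-shadow has density at least $\mu^{g/k}$.
\item \emph{Katona} \cite{Ka}. If any two members of a family $\cF$ of $k$-sets share more than $\ell$ points, then its $(k-\ell)$-shadow has size at least $\frac k{k-\ell}|\cF|$.
\item \emph{Harper} \cite{Ha}. Among subsets of $Q_N$ of a given size, the size of the $h$-neighbourhood is minimized by a set lying between $\cB(0,s-1)$ and $\cB(0,s)$ for some $s$.
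\item \emph{Frankl} \cite{Fr17} (equality in Kleitman's theorem). If $N\ge2r+2$, a subset of $Q_N$ of diameter at most $2r$ and size at least $V_N(r)$ is a ball of radius $r$.
\end{itemize}

\section{The optimal exponent}\label{sec:exp}

For $x,y\in Q_n$, let $t_{ij}(x,y)$ be the number of coordinates in which $x$ equals $i$ and $y$ equals $j$. A \emph{label} in dimension $n$ is an array $m=(m_{ij})_{i,j\in\{0,1\}}$ of nonnegative integers whose \emph{width} $w=(n-\sum m_{ij})/2$ is a nonnegative integer. Call $(A,B)$ \emph{$(n,m)$-free} if, for all $x\in A$ and $y\in B$,
\[
|x|=m_{10}+m_{11}+w,\qquad |y|=m_{01}+m_{11}+w,\qquad |x\cap y|\notin[m_{11},m_{11}+w].
\]
Given the sizes, the last condition says that $t_{ij}(x,y)<m_{ij}$ for some $i,j$. Put
\[
F_+(n,m)=nH(m_{10}/n)+nH(m_{01}/n),\qquad F_-(n,m)=nH(m_{00}/n)+nH(m_{11}/n).
\]
Freeness is preserved if we complement $A$ and swap the rows of $m$, or complement $B$ and swap the columns. Either operation exchanges $F_+$ and $F_-$.

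\begin{proposition}\label{prop:main}
For $n\ge2$, every $(n,m)$-free pair of nonempty families satisfies
\[
\ln(|A||B|)\le\max(F_+,F_-)+O(n^{2/3}\ln n).
\]
\end{proposition}

The case $w=0$ gives the upper bound in Theorem~\ref{thm:cross}, since $e^{nH(j/n)}\le(n+1)\binom nj$.

\subsection{Labels with a small entry}

\begin{lemma}\label{lem:boundary}
Every $(n,m)$-free pair satisfies $|A||B|\le4n^{2\min m_{ij}}e^{\max(F_+,F_-)}$.
\end{lemma}

\begin{proof}
We first show that, for $a,b>0$ and any nonempty $A,B\subseteq Q_n$, some pair in $A\times B$ satisfies
\begin{equation}\label{eq:onesided}
|A||B|\,a^{t_{10}}b^{t_{01}}\le\bigl((1+a)(1+b)\bigr)^n.
\end{equation}
Let $X_i$ and $Y_j$ count the members of $A$ and $B$ with last coordinate $i$ and $j$ respectively. Let $M=\max(X_0Y_0,\,X_1Y_1,\,X_1Y_0/a,\,X_0Y_1/b)$. By induction on $n$, it suffices to show that $|A||B|\le(1+a)(1+b)M$. This is clear if $Y_0Y_1=0$. Otherwise, with $\tau=Y_1/Y_0$,
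\[
|A||B|/M\le(1+\tau)\min\{1+a,\ a+b/\tau,\ (1+b)/\tau\}.
\]
The first term suffices for $\tau\le b$, and the third for $\tau\ge1/a$. The convex function $(1+\tau)(a+b/\tau)$ equals $(1+a)(1+b)$ at both $b$ and $1/a$, so the second term suffices between them. This proves \eqref{eq:onesided}.

Now suppose that a free pair has all intersections above the forbidden interval. Then $m_{10}-t_{10}=m_{01}-t_{01}>0$ for every pair. If $ab\le1$, then \eqref{eq:onesided} gives $|A||B|\le((1+a)(1+b))^na^{-m_{10}}b^{-m_{01}}$. Take $a=(m_{10}+\xi)/(n-m_{10}+\xi)$ and $b=(m_{01}+\xi)/(n-m_{01}+\xi)$, and let $\xi\downarrow0$. This gives $|A||B|\le e^{F_+}$. By symmetry, $|A||B|\le e^{F_-}$ if all intersections lie below the interval.

In general, we may assume by symmetry that $\ell=m_{11}$ is the smallest entry. Call an $\ell$-set \emph{rare} for $A$ if it lies in fewer than $|A|/(2n^\ell)$ members of $A$. Delete the members of $A$ that contain a rare set, and do the same for $B$. At least half of each family survives. If all surviving pairs meet in fewer than $\ell$ points, then $|A||B|\le4e^{F_-}$. Otherwise some $\ell$-set is rare for neither family. The members of the original families that contain it have all intersections above the interval, so $|A||B|\le4n^{2\ell}e^{F_+}$.
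\end{proof}

\subsection{Deleting one coordinate}

A \emph{labelled pair} $(\cA,B)$ in dimension $n$ consists of a family $B\subseteq Q_n$ and a set $\cA$ of pairs $(x,m)$ such that each $(\{x\},B)$ is $(n,m)$-free. Fix positive reals $z_{ij}$ and write $z^m=\prod z_{ij}^{m_{ij}}$. The \emph{weight} of the labelled pair is
\[
W=|B|\sum_{(x,m)\in\cA}z^m .
\]
Assume that all entries of all labels are positive, and choose a coordinate, say the last. Let $\be_{ij}$ be the unit arrays, and put
\begin{gather*}
B_j=\{y:(y,j)\in B\},\qquad \cA_{ij}=\{(x,m-\be_{ij}):((x,i),m)\in\cA\},\\
\cI_j=\{(x,m-\be_{0,1-j}-\be_{1,1-j}):(x,m)\in\cA_{0j}\cap\cA_{1j}\}.
\end{gather*}
The four \emph{children} of $(\cA,B)$ are $(\cA_{0j}\cup\cA_{1j},B_j)$ and $(\cI_j,B_{1-j})$, for $j=0,1$.

Each child is a labelled pair in dimension $n-1$. For the unions this is immediate. Suppose that $(x,m)\in\cA_{00}\cap\cA_{10}$, where $m$ has width $w$, and let $y\in B_1$. Then neither $|x\cap y|$ nor $|x\cap y|+1$ lies in $[m_{11},m_{11}+w]$. So $|x\cap y|\notin[m_{11}-1,m_{11}+w]$. This is the interval of the label $m-\be_{01}-\be_{11}$, which has width $w+1$ and prescribes the correct sizes for $x$ and $y$. The case of $\cI_1$ follows by complementing $B$.

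Passing to a child does not increase $|\cA|$. Each new label arises from an old one by lowering every entry by $0$ or $1$.

\begin{lemma}\label{lem:step}
Write $(a,b,c,d)=(z_{10},z_{01},z_{11},z_{00})$, and let $D(z)$ be the largest of
\begin{align*}
D_1&=(a+d)(1+bc),& D_2&=(b+d)(1+ac),\\ D_3&=(a+c)(1+bd),& D_4&=(b+c)(1+ad).
\end{align*}
Let $W>0$, and let $M$ be the largest weight of a child. Then $W\le D(z)M$. If $B_0$ and $B_1$ are nonempty and $\tau=|B_1|/|B_0|$, then also
\begin{equation}\label{eq:extra}
W\le(1+\tau)\min\{z_{10}+z_{01}/\tau,\ z_{00}+z_{11}/\tau\}\,M .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_j=|B_j|$, and let $X_i$ be the sum of $z^m$ over the elements of $\cA$ with last coordinate $i$. The sum of $z^m$ over $\cA_{ij}$ is $X_i/z_{ij}$, so $X_iY_j\le z_{ij}M$. This gives \eqref{eq:extra} and settles the case $Y_0Y_1=0$. Otherwise, adding the sums over $\cA_{0j}\cup\cA_{1j}$ and $\cA_{0j}\cap\cA_{1j}$ gives
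\[
\frac{X_0}{z_{0j}}+\frac{X_1}{z_{1j}}\le\frac M{Y_j}+\frac{z_{0,1-j}z_{1,1-j}M}{Y_{1-j}}\qquad(j=0,1).
\]
Put $u_i=X_iY_0/M$, so that $W/M=(1+\tau)(u_0+u_1)$. We have $u_0\le\min(d,b/\tau)$, $u_1\le\min(a,c/\tau)$, and
\[
\text{(I)}\quad\frac{u_0}d+\frac{u_1}a\le1+\frac{bc}\tau,\qquad\qquad
\text{(II)}\quad\frac{u_0}b+\frac{u_1}c\le ad+\frac1\tau .
\]
Everything is invariant under the simultaneous swaps $u_0\leftrightarrow u_1$, $a\leftrightarrow d$, $b\leftrightarrow c$. So assume $d\ge a$.

Let $(\tau_1,\tau_2,\tau_3,\tau_4)=(bc,\,b/d,\,c/a,\,1/(ad))$. The bound $u_0+u_1\le a+d$ proves the claim for $\tau\le\tau_1$. The bound $u_0+u_1\le(b+c)/\tau$ proves it for $\tau\ge\tau_4$.

Say that a bound $u_0+u_1\le P+Q/\tau$, with constants $P,Q\ge0$, \emph{joins} $\tau_i$ and $\tau_j$ if $(1+\tau)(P+Q/\tau)$ equals $D_i$ at $\tau_i$ and $D_j$ at $\tau_j$. By convexity, such a bound proves the claim between $\tau_i$ and $\tau_j$. It therefore suffices to find a chain of such bounds from $\tau_1$ to $\tau_4$.
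\begin{itemize}
\item (I) and $u_0\le d$ give $u_0+u_1\le d+abc/\tau$. This joins $\tau_1$ and $\tau_2$.
\item If $b\ge c$, then (II) and $u_0\le b/\tau$ give $u_0+u_1\le acd+b/\tau$. This joins $\tau_2$ and $\tau_4$.
\item If $b<c$, then (II) and $u_1\le c/\tau$ give $u_0+u_1\le abd+c/\tau$. This joins $\tau_3$ and $\tau_4$. Since $1/d\le1/a$ and $1/b>1/c$, some nonnegative combination of (I) and (II) has left side $u_0+u_1$. Both (I) and (II) are equalities at $(u_0,u_1,\tau)=(d,acd,\tau_2)$ and at $(abd,a,\tau_3)$. Hence this combination joins $\tau_2$ and $\tau_3$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:rounds}

Let $N$ be the initial dimension. Put $L=\lceil N^{1/3}\rceil$ and $T=L^2\ln N$. For an $(n,m)$-free pair define
\[
G(n,m)=T\ln\bigl(e^{F_+/T}+e^{F_-/T}\bigr),\qquad \Phi=\ln(|A||B|)-G(n,m).
\]
Note that $0\le G-\max(F_+,F_-)\le T\ln2$. As long as all $m_{ij}>L$, we perform the following \emph{round}, which produces a free pair in dimension $n-L$.

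Put $\theta=e^{F_+/T}/(e^{F_+/T}+e^{F_-/T})$ and $q_{ij}=m_{ij}/(n-m_{ij})$, and set
\begin{gather*}
K_+=(1+q_{10})(1+q_{01}),\qquad K_-=(1+q_{00})(1+q_{11}),\qquad K=K_+^\theta K_-^{1-\theta},\\
z_{10}=q_{10}^\theta,\qquad z_{01}=q_{01}^\theta,\qquad z_{00}=q_{00}^{1-\theta},\qquad z_{11}=q_{11}^{1-\theta}.
\end{gather*}
For $u,v>0$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
u^\theta+v^{1-\theta}\le(1+u)^\theta(1+v)^{1-\theta},\qquad
1+u^\theta v^{1-\theta}\le(1+u)^\theta(1+v)^{1-\theta}.
\end{equation}
Applying these to the two factors of each $D_i$ shows that $D(z)\le K$.

Give every member of $A$ the label $m$. Keeping $z$ fixed, pass $L$ times to a child of largest weight. Any coordinate may be chosen at each step. At most $(L+1)^4$ labels occur at the end. Keep only the label $m'$ that carries the most weight. This gives an $(n',m')$-free pair $(A',B')$ with $n'=n-L$ and
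\begin{equation}\label{eq:round}
|A'||B'|z^{m'}\ge(L+1)^{-4}K^{-L}|A||B|z^m .
\end{equation}

The functions $F_\pm$ are concave in $(n,m)$. Their tangent planes at $(n,m)$ give $F_\pm(n',m')\le F_\pm(n,m)+\delta_\pm$, where
\[
\delta_+=-L\ln K_++\sum_{i\ne j}(m_{ij}-m'_{ij})\ln q_{ij},\qquad
\delta_-=-L\ln K_-+\sum_{i}(m_{ii}-m'_{ii})\ln q_{ii}.
\]
Put $\delta=\theta\delta_++(1-\theta)\delta_-$. Then \eqref{eq:round} says that
\[
\ln(|A'||B'|)-\ln(|A||B|)\ge\delta-4\ln(L+1).
\]
On the other hand, $|\delta_\pm|=O(L\ln N)$, so Hoeffding's lemma gives
\[
G(n',m')-G(n,m)\le T\ln\bigl(\theta e^{\delta_+/T}+(1-\theta)e^{\delta_-/T}\bigr)
\le\delta+\frac{(\delta_+-\delta_-)^2}{8T}=\delta+O(\ln N).
\]
Thus a round lowers $\Phi$ by at most $O(\ln N)$. After at most $N/L$ rounds some entry is at most $L$, and Lemma~\ref{lem:boundary} then gives $\Phi\le O(L\ln N)$. So initially $\Phi\le O(N^{2/3}\ln N)$, as required.\qed

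\subsection{Sharpness, and the Frankl--R\"odl theorem}

For the lower bound in Theorem~\ref{thm:cross} it suffices, by symmetry, to attain the first term. Put
\[
\lambda=\frac{m_{11}+1}{m_{11}+m_{00}+2},\qquad i=\lfloor\lambda(m_{10}-1)\rfloor,\qquad j=\lfloor\lambda(m_{01}-1)\rfloor,
\]
and $s=\ell+1+i+j=\lambda n+O(1)$. Let $A$ consist of the $k$-sets that omit exactly $j$ points of $[s]$. Let $B$ consist of the $k'$-sets that omit exactly $i$ points of $[s]$. All intersections exceed $\ell$, and
\[
|A||B|=\binom si\binom{n-s}{m_{10}-1-i}\cdot\binom sj\binom{n-s}{m_{01}-1-j}.
\]
These two products are terms of the Vandermonde sums for $\binom n{m_{10}-1}$ and $\binom n{m_{01}-1}$. Each is within $O(1)$ places of the largest term. Hence $|A||B|\ge n^{-O(1)}\binom n{m_{10}}\binom n{m_{01}}$, which completes the proof of Theorem~\ref{thm:cross}.

We record the qualitative consequence, due to Frankl and R\"odl, for later use.

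\begin{corollary}\label{cor:FR}
\textup{(a)} For each $\zeta>0$ there is $c>0$ with the following property for large $n$. If all $m_{ij}\ge\zeta n$ in Theorem~\ref{thm:cross}, then any two families of density at least $e^{-cn}$ in the layers $k$ and $k'$ contain a pair meeting in exactly $\ell$ points.

\textup{(b)} There is $c_0>0$ such that, for large $n$, any two subsets of $Q_n$ of density at least $e^{-c_0n}$ contain a pair agreeing in exactly $\lfloor n/2\rfloor$ or $\lfloor n/2\rfloor+1$ coordinates.
\end{corollary}

\begin{proof}
Put $\mu_{ij}=m_{ij}/n$. Strict concavity of $H$ gives
\[
F_+/n=H(\mu_{10})+H(1-\mu_{01})<H(\mu_{10}+\mu_{11})+H(\mu_{10}+\mu_{00})=H(k/n)+H(k'/n),
\]
with a gap depending only on $\zeta$. The same holds for $F_-$, and (a) follows. For (b), if $c_0$ is small then each set has density at least $e^{-2c_0n}$ in some layer within $n/10$ of the middle. One of the two numbers of agreements has the parity allowed by these layers, and (a) applies with $\zeta=1/10$.
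\end{proof}

\section{A removal lemma}

\begin{lemma}\label{lem:removal}
Let $A\subseteq\binom{[n]}a$ and $B\subseteq\binom{[n]}b$, where $a+b<n$, and put $s=\lceil(n-a-b)/2\rceil$. Suppose that $|x\cap y|\ne\ell$ for all $x\in A$, $y\in B$. Then we can delete at most $V_n(\ell-1)\binom{n-s}a$ members of $A$ and at most $V_n(\ell-1)\binom{n-s}b$ members of $B$ so that all remaining pairs satisfy $|x\cap y|>\ell$.
\end{lemma}

\begin{proof}
Suppose that no pair meets in exactly $j+1$ points. We destroy all intersections of size $j$ by deleting at most $\binom nj\binom{n-s}a$ members of $A$ and $\binom nj\binom{n-s}b$ members of $B$. Doing this for $j=\ell-1,\dots,0$ proves the lemma.

Fix a $j$-set $S$, and let $A(S)=\{x\in A:S\subseteq x\}$. Call $x\in A(S)$ \emph{isolated} if there is an $s$-set $U$, disjoint from $x$, such that $x$ is the only member of $A(S)$ contained in $x\cup U$. Bollob\'as's theorem, applied to the pairs $(x,[n]\setminus(x\cup U))$, shows that at most $\binom{n-s}a$ sets are isolated. Define isolated members of $B(S)$ in the same way. Delete the isolated sets for all $S$ simultaneously. Below, $A(S)$ and $B(S)$ denote the families before this deletion.

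Suppose that surviving sets $x,y$ have $x\cap y=S$. The set $R=[n]\setminus(x\cup y)$ has at least $2s-1$ elements. Call $i\in R$ \emph{good for $x$} if some $x'\in A(S)$ satisfies $x'\subseteq x\cup R$ and $\max(x'\cap R)=i$. Call it \emph{good for $y$} if some $y'\in B(S)$ satisfies $y'\subseteq y\cup R$ and $\min(y'\cap R)=i$.

Let $U$ be an $s$-subset of $R$. Since $x$ is not isolated, $x\cup U$ contains another member of $A(S)$. That member has the same size as $x$, so it meets $U$. Thus $U$ contains an element that is good for $x$. So at most $s-1$ elements of $R$ fail to be good for $x$, and likewise for $y$. Some $i$ is therefore good for both. The corresponding sets satisfy $x'\cap y'=S\cup\{i\}$, a contradiction.
\end{proof}

We will use the lemma together with the estimate $\binom{n-s}a\le e^{-sa/n}\binom na$.

\section{Proof of Theorem~\ref{thm:erdos}}\label{sec:erdos}

The stated family has no intersection of size $\ell$. Let $\cF$ be any family with this property, and let $\cF_k$ be its $k$th layer. Let $\cM$ consist of the sets of size greater than $h$ that are missing from $\cF$.

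If $h$ is an integer, the complements of the members of $\cF_h$ form an intersecting family. By the Erd\H{o}s--Ko--Rado theorem, $|\cF_h|\le\binom{n-1}h$, with equality only if all members omit a common point. It therefore suffices to prove that
\begin{equation}\label{eq:erdos}
\sum_{\ell\le k<h}|\cF_k|\le\Bigl(\frac1{1+\eps}+o(1)\Bigr)|\cM|.
\end{equation}
Fix $\delta>0$, small in terms of $\eps$.

\medskip\noindent\emph{Layers with $h-\delta n\le k<h$.}
Let $\partial\cF_k$ be the $(k-\ell)$-shadow of $\cF_k$. The complement of a member of $\partial\cF_k$ has size $2h-k>h$ and meets a member of $\cF_k$ in $\ell$ points. So it lies in $\cM$, and different $k$ give different layers of $\cM$. We show that $|\partial\cF_k|\ge(1+\eps)|\cF_k|$. These layers then contribute at most $|\cM|/(1+\eps)$ to \eqref{eq:erdos}.

Let $\mu=|\cF_k|/\binom nk$. We have $k-\ell\ge n/4$ and $0<(n-k)-(k-\ell)\le2\delta n$, so $\binom n{k-\ell}\ge3^{-2\delta n}\binom nk$. If $\mu\le e^{-\eps n/40}$, the Kruskal--Katona theorem gives
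\[
|\partial\cF_k|\ge\mu^{1-\ell/k}\binom n{k-\ell}\ge e^{\eps^2n/40}\,3^{-2\delta n}|\cF_k|\ge(1+\eps)|\cF_k|.
\]
If $\mu>e^{-\eps n/40}$, apply Lemma~\ref{lem:removal} with $A=B=\overline{\cF_k}$. Here $a=b=n-k\ge n/4$ and $s\ge\eps n/4$, and the forbidden intersection is $2(h-k)\le2\delta n$. We delete at most $2e^{nH(2\delta)-\eps n/16}\binom nk=o(|\cF_k|)$ sets. Any two remaining members of $\cF_k$ share more than $\ell$ points. Since $k/(k-\ell)\ge1+2\eps$, Katona's theorem gives the required bound.

\medskip\noindent\emph{Layers with $\ell\le k<h-\delta n$.}
Put $k_0=\lfloor h\rfloor+1$ and $V=\binom n{k_0}$. Then
\begin{equation}\label{eq:three}
\binom n{k-\ell}\le e^{-\Omega(n)}V,\qquad\binom n{k_0-\ell}=O(V),\qquad\binom n\ell2^n\le e^{-\Omega(n)}V^2 .
\end{equation}
The last estimate holds because $H(\lambda)+\ln2<1.296<1.300<2H((1-\lambda)/2)$ for $0\le\lambda\le0.29$.

For $Y\subseteq\binom{[n]}k$, let $\Gamma(Y)$ consist of the $k_0$-sets that meet some member of $Y$ in exactly $\ell$ points. By Theorem~\ref{thm:cross} and \eqref{eq:three}, there is $c=c(\eps,\delta)>0$ such that
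\begin{equation}\label{eq:gamma}
|\cF_k|\le e^{-cn}V,\qquad\text{and}\qquad |Y|\le e^{-cn}V\ \text{ whenever }|\Gamma(Y)|\le V/2 .
\end{equation}
For the first bound take $A=B=\cF_k$, or use $|\cF_k|\le\binom n\ell$ if $k=\ell$. For the second take $A=Y$ and $B=\binom{[n]}{k_0}\setminus\Gamma(Y)$.

Suppose that $\cF_k$ has density $\mu>0$, and put $\eta=|\Gamma(\cF_k)|/V$. Then $|\cM|\ge\eta V$. Also $\eta\ge\mu$, because $\Gamma$ is the neighbourhood map of a nonempty biregular bipartite graph. If $\eta>1/2$, then \eqref{eq:gamma} gives $|\cF_k|\le2e^{-cn}|\cM|$.

Otherwise, let $Y$ be the union of $J=\lfloor1/(2\eta)\rfloor$ independent randomly permuted copies of $\cF_k$. We always have $|\Gamma(Y)|\le V/2$. The expected density of $Y$ is $1-(1-\mu)^J\ge J\mu/2\ge\mu/(8\eta)$. So \eqref{eq:gamma} gives $|\cF_k|\le8\eta e^{-cn}V\le8e^{-cn}|\cM|$. These layers therefore contribute $o(1)|\cM|$ in total, which proves \eqref{eq:erdos}.\qed

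\section{Proof of Theorem~\ref{thm:codes}}\label{sec:codes}

\subsection{Setting and isoperimetry}

Put $N=n-1$, $r=d/2-1$ and $r'=N-3r-3$. Then $2r+2\le N\le4r+3$, so $r'\le r$. Words of different weight parity are never at distance $d$. Deleting the last coordinate maps each parity class of $Q_n$ bijectively onto $Q_N$, and pairs at distance $d$ correspond exactly to pairs at distance $2r+1$ or $2r+2$. The set $\cB(c,r)\cup\cB(\bar c,r')$ avoids both distances.

Write $V(s)=V_N(s)$ and $V=V(r)$. It remains to prove the following for large $N$.
\begin{quote}
If $A\subseteq Q_N$ avoids the distances $2r+1$ and $2r+2$, and $|A|\ge V+V(r')$, then $A=\cB(c,r)\cup\cB(\bar c,r')$ for some $c$.
\end{quote}
Suppose not. Then there is a sequence of counterexamples with $N\to\infty$ and $r/N\to p\in[1/4,1/2]$. Asymptotic notation refers to this sequence, and we pass to subsequences freely.

The \emph{components} of a set are those of the graph joining points at distance at most $2$. Write $\cN_h(X)$ for the closed $h$-neighbourhood of $X$. Distinct components have disjoint $1$-neighbourhoods. If $z\in A$ and $C$ is a component of $A$, then the distances from $z$ to the points of $C$ are either all at most $2r$ or all at least $2r+3$. Indeed, they change by at most $2$ along an edge. In particular, $C$ has diameter at most $2r$.

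Extend $V(\cdot)$ to the reals by linear interpolation between integers. Then $V(s)+V(N-1-s)=2^N$. For nonempty $X$, define $\rho(X)\in[0,N]$ by $V(\rho(X))=|X|$. Taking an upper shadow does not decrease density, so Harper's theorem gives
\begin{equation}\label{eq:H1}
|\cN_h(X)|\ge V(\rho(X)+h).
\end{equation}
Suppose that all distances between $X$ and $Y$ are at most $h$, where $h<N$. Then $\bar Y$ is disjoint from $\cN_{N-h-1}(X)$, so
\begin{equation}\label{eq:H2}
|Y|\le V(h-\rho(X)).
\end{equation}
In particular, a set of diameter at most $h<N$ has size at most $V(h/2)$.

We need a refinement. Suppose in addition that $\rho(X)=r-\eta$ with $0\le\eta<1$, and that $h=r+k$ for an integer $k\le r+1$. Then
\begin{equation}\label{eq:H3}
|Y|\le V(k)+\eta^\sigma\binom N{k+1},\qquad\text{where }\sigma=\frac{N-r-2}r .
\end{equation}
For $k\le-2$ this follows from \eqref{eq:H2}. Otherwise put $u=N-k-1$. By Harper's theorem, in bounding $|\cN_{u-r}(X)|$ from below we may assume that $X$ consists of $\cB(0,r-1)$ and a fraction $1-\eta$ of the $r$-sets. Then $\cN_{u-r}(X)$ contains $\cB(0,u-1)$. Suppose that it misses a fraction $\beta$ of the $u$-sets. The $r$-shadow of these sets avoids $X$, so $\beta^{r/u}\le\eta$ by Kruskal--Katona. This proves \eqref{eq:H3}.

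Finally, define $\phi$ on $[0,2^N]$ by $\phi(V(s))=V(s+1)$ for $-1\le s\le N$. For integers $s$, its slope on $[V(s-1),V(s)]$ is $(N-s)/(s+1)$. So $\phi$ is concave, and $\phi(0)=1$. Hence $V(s+1)/V(s)$ is nonincreasing, and \eqref{eq:H1} gives, for integers $0\le s\le N$,
\begin{equation}\label{eq:H4}
|\cN_1(X)|\ge\frac{N-s}{s+1}|X|\qquad\text{if }|X|\le V(s).
\end{equation}
Put $R=V(r+1)/V$.

\subsection{The case $p<1/2$: approximate structure}

Here $V=e^{NH(p)+o(N)}$. Call a sequence of sets \emph{large} if their sizes are at least $e^{-o(N)}V$. Call a sequence of sets or numbers \emph{negligible} if the sizes are at most $e^{-\Omega(N)}V$. A sequence of sets that is not negligible has a large subsequence. A \emph{cluster} with centre $c$ is a large subset of $A$ contained in $\cB(c,pN+o(N))$.

\begin{lemma}\label{lem:cluster}
Every large set $A'\subseteq A$ contains a cluster, along a subsequence.
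\end{lemma}

\begin{proof}
Suppose not. By a diagonal argument there is $\eps>0$, with $p+2\eps<1/2$, such that for large $N$ every ball of radius $(p+2\eps)N$ contains at most $e^{-\eps N}V$ points of $A'$.

By averaging over translations of the cube, we may assume that the part $A_0$ of $A'$ in the layer $\lfloor N/2\rfloor$ is large. The pair $(A_0,A_0)$ is $(N,m)$-free, with width $0$, $m_{10}=m_{01}=r+1$, and both $m_{00}$ and $m_{11}$ equal to $(1/2-p+o(1))N$. Since $p\ge1/4$, we have $\max(F_+,F_-)=2NH(p)+o(N)$. So the quantity $\Phi$ of Section~\ref{sec:rounds} is at least $-o(N)$.

Run $\lfloor\gamma N/L\rfloor$ rounds on this pair, where $\gamma>0$ is a small constant. The ratios $m_{ij}/n$ change by $O(\gamma)$ in total. So $K$ and the $z_{ij}$ stay between positive constants depending only on $p$. It follows that the current labelled pair always satisfies $|\cA||B|\ge e^{-O(\gamma N)}|A_0|^2$. Since $|\cA|\le|A_0|$, we get $|B|\ge e^{-O(\gamma N)}|A_0|$.

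The current family $B$ is the part of $A_0$ in some subcube. Suppose that in every remaining coordinate the less frequent value in $B$ has frequency below $p+\eps$. By Markov's inequality, a fraction at least $\eps$ of $B$ then lies within distance $(p+2\eps)N$ of the coordinatewise majority. This is impossible for small $\gamma$. So at every step we can choose a coordinate with $|B_1|/|B|\in[p+\eps,1-p-\eps]$. Then $\tau=|B_1|/|B_0|$ lies in a fixed compact subset of $(q,1/q)$, where $q=p/(1-p)$.

Consider the limiting initial values $q_{10}=q_{01}=q$ and $q_{00}=q_{11}=q'$, where $q'=(1-2p)/(1+2p)$. They satisfy $0<q'\le q<1$. At these values, Lemma~\ref{lem:step} bounds $W/M$ by a number strictly less than $K$, for every $\theta\in[0,1]$ and every such $\tau$:
\begin{itemize}
\item If $0<\theta<1$, the first inequality in \eqref{eq:holder} is strict, because $qq'\ne1$. So $D(z)<K$.
\item If $\theta=1$, then \eqref{eq:extra} gives the bound $q(2+\tau+1/\tau)<(1+q)^2=K$.
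\item If $\theta=0$, the same holds with $q'$ in place of $q$.
\end{itemize}
By continuity and compactness, there is $c>0$ such that, for small $\gamma$ and large $N$, every step has $W\le e^{-c}KM$. Each round therefore raises $\Phi$ by at least $cL-O(\ln N)$. At the end $\Phi\ge c\gamma N-o(N)$, contradicting Proposition~\ref{prop:main}.
\end{proof}

\begin{lemma}\label{lem:centres}
Suppose that the centres of two clusters are at distance $(\kappa+o(1))N$. Then either $\kappa=0$, or $\kappa=1$ and $p=1/4$.
\end{lemma}

\begin{proof}
Let $I$ be the set of coordinates where the centres differ, and let $J$ be its complement. Suppose that $0<\kappa<1$. By pigeonholing, we may assume that within each cluster the distance to its centre is constant on $I$ and constant on $J$. The clusters are large, and $H$ is strictly concave with $H'(p)>0$. So these distances are $(p+o(1))|I|$ and $(p+o(1))|J|$, and each cluster has density $e^{-o(N)}$ in a product of two layers.

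The possible distances between the two layers on $I$, divided by $|I|$, range asymptotically over $[1-2p,1]$. On $J$ the corresponding range is $[0,2p]$. Since $1-2p\le2p<1$, for a small constant $\xi>0$ the distances
\[
d_I=2p|I|+\xi N+o(N),\qquad d_J=2p|J|-\xi N+o(N)
\]
lie in the interiors of these ranges. Thus Corollary~\ref{cor:FR}(a) applies to them. Choose them to have the parities allowed by the layers, with $d_I+d_J\in\{2r+1,2r+2\}$.

In each cluster, consider the traces on $I$ whose fibres have at least half the average density. These traces have density $e^{-o(N)}$ in their layer. Corollary~\ref{cor:FR}(a) gives two of them, one from each cluster, at distance $d_I$. Applied again, it gives points of their fibres at distance $d_J$. This is a forbidden pair.

If $\kappa=1$ and $p>1/4$, make the trace on $J$ constant in each cluster, at the cost of a factor $2^{|J|}=e^{o(N)}$. Now $2p$ is interior to $[1-2p,1]$, so the same argument on $I$ alone gives a forbidden pair.
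\end{proof}

\begin{lemma}\label{lem:structure}
Along a subsequence, $A$ is a disjoint union $A^+\cup A^-\cup E$ with the following properties. The set $E$ is negligible, $A^+$ and $A^-$ have diameter at most $2r$, and all distances between $A^+$ and $A^-$ are at least $2r+3$. If $p>1/4$, then $A^-=\varnothing$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cluster} there is a cluster, and we may assume that its centre is $0$. Fix $\eps>0$, small in terms of $p$. Let $A^+$ consist of the $x\in A$ with $\bigl||x|-pN\bigr|\le\eps N$. If $p=1/4$, let $A^-$ consist of the $x\in A$ with $\bigl||\bar x|-pN\bigr|\le\eps N$. Otherwise let $A^-=\varnothing$.

The rest of $A$ is negligible. If it were not, it would contain a cluster along a subsequence. By Lemma~\ref{lem:centres}, the centre would be within $o(N)$ of $0$, or of $\bar0$ with $p=1/4$. Being disjoint from $A^+\cup A^-$, this cluster would lie in a ball of radius $(p-\eps)N$, so it could not be large.

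Now apply Lemma~\ref{lem:removal} to every pair of layers of $(A^+,A^+)$, of $(\overline{A^-},\overline{A^-})$ and of $(A^+,\overline{A^-})$. In the first two cases the distances $2r+1$ and $2r+2$ are forbidden. In the third case $N-2r-2$ and $N-2r-1$ are forbidden. So for layers $a,b$ there is always a forbidden distance $d'=2pN+o(N)$ with the parity of $a+b$. It corresponds to the intersection size $\ell=(a+b-d')/2\le2\eps N$. (If $\ell<0$, nothing needs to be deleted.)

After the deletions, all distances between the two layers are at most $d'-2$, which gives the stated properties. The total number of deleted points is at most
\[
\exp\Bigl(N\bigl[H(2\eps)+H(p+\eps)-(1/2-p-\eps)(p-\eps)+o(1)\bigr]\Bigr).
\]
This is negligible for small $\eps$.
\end{proof}

\subsection{The case $p<1/2$: exact structure}

We have $V(r-1)/V\to p/(1-p)\in(0,1)$ and $\sigma\to(1-p)/p>1$. Also $\binom Nr=\Theta(V)$ and $\binom N{r+2}=O(V)$. The function $\phi(x)-Rx$ is concave on $[0,V]$ and nonnegative at both ends. At $x=V(r-1)$ its slope drops by $\frac{N+1}{r(r+1)}\ge\frac1N$. Hence there is a constant $c>0$ such that
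\begin{equation}\label{eq:strict}
|\cN_1(X)|\ge R\Bigl(|X|+\frac cN\min(|X|,V-|X|)\Bigr)\qquad\text{if }|X|\le V .
\end{equation}
Take the decomposition of Lemma~\ref{lem:structure}, named so that $|A^+|\ge|A^-|$. By \eqref{eq:H2}, $|A^+|\le V$.

\medskip\noindent\emph{Step 1: $V-|A^+|$ is negligible.}
This follows at once from $|A|\ge V+V(r')$ if $A^-=\varnothing$ or $r'=r$. Otherwise $p=1/4$ and $r'<r$. Write $\rho(A^+)=r-\eta$. Since $|A^+|\ge(1/2-o(1))V$ and $V(r-1)=(1/3+o(1))V$, we have $\eta\le3/4+o(1)$. All distances between $A^+$ and $\overline{A^-}$ are at most $N-2r-3=r+r'$. So \eqref{eq:H3} gives
\[
V+V(r')\le|A|\le V-\eta\binom Nr+V(r')+\eta^\sigma\binom Nr+|E| .
\]
It follows that $\eta\le e^{-\Omega(N)}$.

\medskip\noindent\emph{Step 2: $A$ has a component $C$ with $V-|C|$ negligible.}
The set $\cN_1(A^+)$ has diameter at most $2r+2<N$, so its size is at most $V(r+1)=RV$. Summing \eqref{eq:strict} over the components $C_i$ of $A^+$ gives
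\[
\frac cN\sum_i\min(|C_i|,V-|C_i|)\le V-|A^+| .
\]
Every component other than the largest has size at most $V/2$, so their union is negligible. Let $C$ be the component of $A$ that contains the largest $C_i$. It has diameter at most $2r$. So, with a new value of $\eta$, we have $\rho(C)=r-\eta$ and $0\le\eta\le e^{-\Omega(N)}$.

\medskip\noindent\emph{Step 3: $\eta=0$.}
Let $P$ consist of the points of $A\setminus C$ that are within distance $2r$ of every point of $C$. Every point of $Z=A\setminus(C\cup P)$ is at distance at least $2r+3$ from every point of $C$. Apply \eqref{eq:H3} with $X=C$ and with $(Y,k)$ equal to $(\bar Z,r')$, $(C\cup P,r)$ and $(\cN_1(C\cup P),r+1)$ in turn. This gives
\begin{gather*}
|Z|\le V(r')+O(\eta^\sigma V),\qquad |C|+|P|\le V+O(\eta^\sigma V),\\
|\cN_1(C)|+|\cN_1(P)|\le RV+O(\eta^\sigma V).
\end{gather*}
By the second bound, $|P|\le V/2$. The third bound and \eqref{eq:strict} then give $(1+c/N)|P|\le V-|C|+O(\eta^\sigma V)$. Since $V-|C|=\eta\binom Nr$, we obtain
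\[
|A|=|C|+|P|+|Z|\le V+V(r')-\Omega(\eta V/N)+O(\eta^\sigma V).
\]
As $|A|\ge V+V(r')$ and $\eta^{\sigma-1}=o(1/N)$, this forces $\eta=0$.

So $P=\varnothing$, and Frankl's theorem gives $C=\cB(v,r)$ for some $v$. A point at distance at least $2r+3$ from this ball lies in $\cB(\bar v,r')$. Thus $A\subseteq\cB(v,r)\cup\cB(\bar v,r')$, and equality holds by counting. So $A$ is not a counterexample.

\subsection{The case $p=1/2$}

Now $t=N-2r$ satisfies $2\le t=o(N)$. Also $r'<0$ and $R=1+o(1)$. No two points of $A$ agree in exactly $t-2$ or $t-1$ coordinates.

Let $P$ consist of the points of $A$ at distance at least $2r+3$ from some point of $A$, and let $S=A\setminus P$. Both sets are unions of components. Each component in $P$ lies in $\cB(\bar z,t-3)$ for some $z\in A$. Applying \eqref{eq:H4} within each component gives
\begin{equation}\label{eq:lambda}
|\cN_1(X)|\ge\lambda|X|\quad\text{for all }X\subseteq P,\qquad\text{where }\lambda=\frac{N-t}{t+1}\to\infty .
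\end{equation}

\noindent\emph{Step 1: $|P|\le V/2$.}
By a \emph{$k$-cube} we mean a subcube whose free coordinates are $1,\dots,k$. Let $c_0$ be as in Corollary~\ref{cor:FR}(b), and let $j_0$ be a large constant. For $j_0\le j\le N+1$, let $P_j$ consist of the $x\in P$ such that, for every $k$ with $j\le k\le N$, the set $P$ has density at least $e^{-c_0k}$ in the $k$-cube through $x$. Thus $P_{j_0}\subseteq\dots\subseteq P_{N+1}=P$.

Let $j\le N$ and $x,y\in P_j$. Let $g_k$ be the number of coordinates outside $[k]$ in which $x$ and $y$ agree. Corollary~\ref{cor:FR}(b), applied to their $k$-cubes, shows that $g_k+\lfloor k/2\rfloor\ne t-2$ for $j\le k\le N$. This quantity changes by at most $1$ when $k$ changes by $1$, and it exceeds $t-2$ at $k=N$. Hence $g_j\ge t-1-\lfloor j/2\rfloor$.

For $j_0\le j\le N$, let $U_j$ be the union of the $j$-cubes that meet $P_{j+1}$. By the last paragraph, any two points of $U_j$ agree in at least $t-j$ coordinates. (For $j=N$ this is trivial.) So $U_j$ has diameter at most $2r+j$. Any set of diameter at most $2r+j$ has size at most $2V(r+j)\le2R^jV$. This follows from \eqref{eq:H2} if $j<t$, and from $2V(r+j)\ge2^N$ otherwise. Using \eqref{eq:lambda}, we get
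\[
|P_{j+1}\setminus P_j|\le e^{-c_0j}|U_j|\le2(Re^{-c_0})^jV,\qquad
\lambda|P_{j_0}|\le|\cN_1(U_{j_0})|\le2R^{j_0+2}V .
\]
Since $R\to1$ and $\lambda\to\infty$, summing these bounds gives $|P|\le V/2$ when $j_0$ and then $N$ are large.

\medskip\noindent\emph{Step 2: $P=\varnothing$.}
The set $S$ has diameter at most $2r$ and size at least $V/2$. Write $\rho(S)=r-u$, where $u\ge0$. The sets $\cN_1(S)$ and $\cN_1(P)$ are disjoint, and all their points are within distance $2r+1<N$ of every point of $S$. So \eqref{eq:H1}, \eqref{eq:H2} and \eqref{eq:lambda} give
\begin{equation}\label{eq:last}
\lambda|P|\le V(r+1+u)-V(r+1-u).
\end{equation}
If $u=0$ we are done. Otherwise put $k=\lceil u\rceil$. We have $V(r-k+1)\ge V/2$, and $\binom Ns/V(s)$ is nonincreasing in $s$. Hence $\binom N{r-i}\ge\frac12\binom Nr$ for $0\le i\le k-1$. In particular, $V-|S|\ge\frac u2\binom Nr$.

Log-concavity of the binomial coefficients now gives $\binom N{r+i}\le2\binom Nr$ for $0\le i\le k-1$. Each of the next two coefficients is at most twice its predecessor. So $\binom Nj\le8\binom Nr$ for all $j\le r+k+1$. By \eqref{eq:last} and $|S|+|P|\ge V$,
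\[
\lambda|P|\le16u\binom Nr\le32(V-|S|)\le32|P| .
\]
Since $\lambda\to\infty$, we conclude that $P=\varnothing$.

Thus $A$ has diameter at most $2r$ and size at least $V$. By Frankl's theorem it is a ball of radius $r$, so again it is not a counterexample. This completes the proof of Theorem~\ref{thm:codes}.\qed

\begin{thebibliography}{99}\small
\bibitem{AKKR} A. Akhiiarov, M. Koshelev, A. Kupavskii and A. Raigorodskii, A polynomial method over formal power series, arXiv:2610.39460.
\bibitem{Bo} B. Bollob\'as, On generalized graphs, \emph{Acta Math. Acad. Sci. Hungar.} 16 (1965).
\bibitem{BT} B. Bollob\'as and A. Thomason, Threshold functions, \emph{Combinatorica} 7 (1987).
\bibitem{DK} P. Dodos and M. Karamanlis, Forbidden sparse intersections, arXiv:2303.16015.
\bibitem{EKL} D. Ellis, N. Keller and N. Lifshitz, Stability for the complete intersection theorem, and the forbidden intersection problem of Erd\H{o}s and S\'os, \emph{J. Eur. Math. Soc.} 26 (2024).
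\bibitem{Fr86} P. Frankl, Orthogonal vectors in the $n$-dimensional cube and codes with missing distances, \emph{Combinatorica} 6 (1986).
\bibitem{Fr17} P. Frankl, A stability result for families with fixed diameter, \emph{Combin. Probab. Comput.} 26 (2017).
\bibitem{FF} P. Frankl and Z. F\"uredi, On hypergraphs without two edges intersecting in a given number of vertices, \emph{J. Combin. Theory Ser. A} 36 (1984).
\bibitem{FR} P. Frankl and V. R\"odl, Forbidden intersections, \emph{Trans. Amer. Math. Soc.} 300 (1987), 259--286.
\bibitem{FW} P. Frankl and R. M. Wilson, Intersection theorems with geometric consequences, \emph{Combinatorica} 1 (1981).
\bibitem{Ha} L. H. Harper, Optimal numberings and isoperimetric problems on graphs, \emph{J. Combin. Theory} 1 (1966).
\bibitem{cap} A. Ibiapina, C. Gomes, A. Pio, S. Belo and E. Ferreira, An orthogonality inequality in $\mathbb{RP}^{n-1}$ and the double-cap conjecture, arXiv:2610.27523.
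\bibitem{IT} F. Ihringer and H. Tanaka, The independence number of the orthogonality graph in dimension $2^k$, \emph{Combinatorica} 39 (2019); arXiv:1901.04860.
\bibitem{JY} J. Jiang and C. Yang, Binary codes with a forbidden distance, arXiv:2611.04523.
\bibitem{Ka} G. O. H. Katona, Intersection theorems for systems of finite sets, \emph{Acta Math. Acad. Sci. Hungar.} 15 (1964).
\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, Forbidden intersections for codes, arXiv:2103.05050.
\bibitem{KL} P. Keevash and E. Long, Frankl--R\"odl-type theorems for codes and permutations, \emph{Trans. Amer. Math. Soc.} 369 (2017).
\bibitem{KSZ} A. Kupavskii, A. Sagdeev and D. Zakharov, Cutting corners, arXiv:2211.17150.
\end{thebibliography}

\end{document}
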